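\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\leG}{\le_{G}}

\begin{document}

\title{Brunn-Minkowski type inequalities for Grothendieck polynomials}
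\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the four functions theorem and its Brunn-Minkowski type variants remain true when the counting measure is replaced by stable Grothendieck polynomials, and the two sides are compared coefficient by coefficient in the Grothendieck basis. In particular, we prove the conjecture of Thomas and Yong on differences of products of Schubert classes in the $K$-theory of Grassmannians.
\end{abstract}

\maketitle

\section{Introduction}

The four functions theorem of Ahlswede and Daykin \cite{AD} and the discrete Brunn-Minkowski inequality of Klartag and Lehec \cite{KL} express a single concavity property of the counting measure on $\ZZ^N$. To state it, call a function $t:\ZZ\times\ZZ\to\ZZ$ a \emph{mean} if
\begin{enumerate}[label=(P\arabic*)]
\item $t(0,0)=0$, and $t(a+c,b+c)=t(a,b)+c$ for all $a,b,c\in\ZZ$;
\item $t$ is non-decreasing in each variable.
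\end{enumerate}
The complementary function $a+b-t(a,b)$ is then a mean as well. For integer vectors $x,y$ put $T(x,y)=(t(x_j,y_j))_j$ and $T'(x,y)=x+y-T(x,y)$. The following is a special case of a theorem of Halikias, Klartag and Slomka \cite[Theorem 1.3]{HKS}.

\begin{thm}\label{thm:HKS}
Let $t$ be a mean, and let $f,g,h,k:\ZZ^N\to[0,\infty)$ be such that $f(x)g(y)\le h(T(x,y))\,k(T'(x,y))$ for all $x,y\in\ZZ^N$. Then
\[
\Big(\sum_{x}f(x)\Big)\Big(\sum_{x}g(x)\Big)\le\Big(\sum_{x}h(x)\Big)\Big(\sum_{x}k(x)\Big).
\]
\end{thm}

\noindent The mean $\min(a,b)$ gives the theorem of Ahlswede and Daykin. The mean $\lfloor (a+b)/2\rfloor$ gives that of Klartag and Lehec, and in the limit the classical Brunn-Minkowski inequality.

\medskip
Okounkov \cite{Ok97,Ok03} proposed that concavity of this kind should also hold with values in ordered rings, the main example being the assignment of the Schur function $s_\lambda$ to a partition $\lambda$. Lam, Postnikov and Pylyavskyy \cite{LPP} confirmed this example by showing that
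\begin{equation}\label{eq:LPP}
s_{\lambda\wedge\mu}\,s_{\lambda\vee\mu}-s_\lambda s_\mu
\qquad\text{and}\qquad
s_{\lfloor(\lambda+\mu)/2\rfloor}\,s_{\lceil(\lambda+\mu)/2\rceil}-s_\lambda s_\mu
\end{equation}
are non-negative combinations of Schur functions. Here $\lambda\wedge\mu$ and $\lambda\vee\mu$ are the intersection and the union of Young diagrams. Recently, Speyer \cite{Sp} used the four functions theorem to prove a conjectured generalization of \eqref{eq:LPP}.

Schur functions represent Schubert classes in the cohomology of Grassmannians. In $K$-theory their role is played by the \emph{stable Grothendieck polynomials}, which we take without signs:
\[
G_\lambda=\sum_{P}\ \prod_{i\ge1}x_i^{\#\{\text{boxes of $P$ containing $i$}\}}.
\]
The sum runs over all fillings $P$ of the boxes of $\lambda$ by finite non-empty sets of positive integers, such that every choice of one element from each box is a semistandard tableau. By the work of Buch \cite{Buch}, there are finite expansions
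\begin{equation}\label{eq:Buch}
G_\lambda G_\mu=\sum_\nu c_{\lambda\mu}^\nu G_\nu,
\qquad
[\cO_{X_\lambda}]\cdot[\cO_{X_\mu}]=\sum_\nu(-1)^{|\nu|-|\lambda|-|\mu|}c_{\lambda\mu}^\nu\,[\cO_{X_\nu}],
\end{equation}
where the $c_{\lambda\mu}^\nu$ are non-negative integers that vanish unless $\lambda,\mu\subseteq\nu$. The second expansion takes place in the $K$-theory of any Grassmannian, and $X_\lambda$ is the Schubert variety of codimension $|\lambda|$. When $|\nu|=|\lambda|+|\mu|$, the number $c_{\lambda\mu}^\nu$ is the Littlewood-Richardson coefficient. We write
\[
\sum_\nu a_\nu G_\nu\ \leG\ \sum_\nu b_\nu G_\nu\qquad\text{if $a_\nu\le b_\nu$ for all $\nu$.}
\]
Each $G_\nu$ is a non-negative combination of Schur functions \cite{Len}, so this relation implies that the difference is Schur positive. The converse is false.

In 2009, Thomas and Yong \cite[Conjecture 9.2]{TY} conjectured that $G_\lambda G_\mu\leG G_{\lambda\wedge\mu}G_{\lambda\vee\mu}$. Chan, Chen, Pak and Soskin \cite{CCPS} proved a Schur positive form of the four functions theorem, and deduced Mihalcea's weaker conjecture that the difference of the two products is Schur positive; see also Guo, Kang and Liu \cite{GKL}. The conjecture of Thomas and Yong is recorded as open in \cite{CCPS}.

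\medskip
In this paper we prove that Theorem \ref{thm:HKS} holds, for every mean, with values in the ring of Grothendieck polynomials ordered by $\leG$. The means act on the diagonals of Young diagrams. Let $\YY$ be the set of all partitions. For $\lambda\in\YY$ define $d(\lambda)=(d_j(\lambda))_{j\in\ZZ}$ by
\[
d_j(\lambda)=\#\{\text{boxes $(r,c)$ of $\lambda$ with } c-r=j\}.
\]
Up to a shift, these numbers are the ranks that define $X_\lambda$. A finitely supported integer sequence $x$ equals $d(\lambda)$ for some $\lambda$ if and only if
\begin{equation}\label{eq:diag}
0\le x_j-x_{j+1}\le1\quad(j\ge0),\qquad 0\le x_{j+1}-x_j\le1\quad(j<0).
\end{equation}
By (P1) and (P2), an inequality of the form $x_j-x_{j'}\le c$ which holds for $x$ and for $y$ also holds for $T(x,y)$ and $T'(x,y)$. Identifying $\lambda$ with $d(\lambda)$, we thus obtain two operations $T,T':\YY\times\YY\to\YY$. For $t=\min$ they are $\lambda\wedge\mu$ and $\lambda\vee\mu$. Our main result reads as follows.

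\begin{thm}\label{thm:main}
Let $t$ be a mean, and let $f,g,h,k:\YY\to[0,\infty)$ be such that
\[
f(\lambda)g(\mu)\le h(T(\lambda,\mu))\,k(T'(\lambda,\mu))\qquad\forall\lambda,\mu\in\YY.
\]
Then
\[
\Big(\sum_{\lambda}f(\lambda)G_\lambda\Big)\Big(\sum_{\lambda}g(\lambda)G_\lambda\Big)\ \leG\ \Big(\sum_{\lambda}h(\lambda)G_\lambda\Big)\Big(\sum_{\lambda}k(\lambda)G_\lambda\Big).
\]
\end{thm}

\noindent The coefficient of each $G_\nu$ is a finite sum, so no convergence assumption is needed. Taking the four functions to be indicators of single partitions, we obtain:

\begin{cor}\label{cor:TY}
For every mean and all $\lambda,\mu\in\YY$ we have $G_\lambda G_\mu\leG G_{T(\lambda,\mu)}G_{T'(\lambda,\mu)}$. In particular, the conjecture of Thomas and Yong is true:
\[
c_{\lambda\mu}^\nu\le c_{\lambda\wedge\mu,\,\lambda\vee\mu}^{\nu}\qquad\forall\lambda,\mu,\nu\in\YY.
\]
\end{cor}

Theorem \ref{thm:main} is reduced to Theorem \ref{thm:HKS} by a structural result, which involves no mean. It says that when $d(\lambda)+d(\mu)$ is fixed, $c_{\lambda\mu}^\nu$ is a sum of indicators of sets that are cut out by equalities of a very simple form.

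\begin{thm}\label{thm:structure}
Fix $\nu\in\YY$ and a finitely supported integer sequence $s$. There exist finitely many finite sets $R_1,\dots,R_q\subset\ZZ\times\ZZ$, not necessarily distinct, such that whenever $d(\lambda)+d(\mu)=s$,
\[
c_{\lambda\mu}^\nu=\#\big\{\,p\ ;\ d_j(\lambda)-d_j(\mu)=d_{j'}(\lambda)-d_{j'}(\mu)\ \text{ for all }(j,j')\in R_p\,\big\}.
\]
\end{thm}

For $|\nu|=|\lambda|+|\mu|$, such a decomposition is provided by the Temperley-Lieb immanants of Rhoades and Skandera \cite{RS05,RS06}, on which both \cite{LPP} and \cite{CCPS} are based. These are indexed by non-crossing matchings, and their positivity comes from Kazhdan-Lusztig theory. Our decomposition is indexed by arbitrary matchings, and it is obtained by degenerating a product of two flag varieties into a Springer fiber. The link between this Springer fiber and the Temperley-Lieb algebra is well known in homology, see e.g.\ \cite{DZ}. The point here is to control the degeneration in $K$-theory, where positivity is then supplied by Brion's theorem \cite{Br02}.

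\medskip
Theorem \ref{thm:structure} is proved in Section \ref{sec:structure}, and Theorem \ref{thm:main} in Section \ref{sec:main}. In Section \ref{sec:related} we discuss related inequalities, among them the $K$-theoretic form of the second inequality in \eqref{eq:LPP}.

\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

The main step is Proposition \ref{prop:core}, which writes the degenerate variety as an alternating sum of pieces indexed by matchings. We start with the combinatorial identity behind it.

Place the points $1,\dots,2n$ in order on a circle. For $0\le i\le 2n$, the \emph{gap} $i$ is the arc between the points $i$ and $i+1$, taken modulo $2n$; thus the gaps $0$ and $2n$ coincide. A \emph{matching} $S$ is a partition of the points into $n$ pairs, called chords, and $\crs(S)$ is the number of pairs of chords that cross. Let $D_S(a,b)$ be the number of chords that separate the gaps $a$ and $b$.

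A \emph{walk} is an integer sequence $\eta=(\eta_0,\dots,\eta_{2n})$ with $\eta_0=\eta_{2n}=0$ and $|\eta_i-\eta_{i-1}|=1$. Put $D_\eta(a,b)=|\eta_a-\eta_b|$. Both $D_S$ and $D_\eta$ are pseudometrics on the set of gaps, in which consecutive gaps are at distance one. The \emph{level} of the point $i$ is $(\eta_{i-1}+\eta_i)/2$. We say that $S$ is \emph{adapted} to $\eta$ if the two ends of each chord have the same level, and any two chords that cross have the same level. Let $\cA(\eta)$ be the set of matchings adapted to $\eta$.

\begin{lem}\label{lem:euler}
For every walk $\eta$ and every matching $M$,
\[
\sum_{S\in\cA(\eta),\ D_S\le D_M}(-1)^{\crs(S)}=
\begin{cases}1,&D_\eta\le D_M,\\0,&\text{otherwise.}\end{cases}
\]
\end{lem}

\noindent When all points have the same level, this is contained in Lam's theorem that the uncrossing order on matchings is Eulerian \cite{Lam}.

\begin{proof}
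Let $1\le i<2n$. If $\{i,i+1\}\notin S$, denote by $S^i$ the matching obtained by interchanging the points $i$ and $i+1$. The chords through these two points cross in exactly one of $S$ and $S^i$, so $\crs(S^i)=\crs(S)\pm1$. Moreover, $D_S$ and $D_{S^i}$ agree on pairs of gaps other than $i$.

If the chords through $i$ and $i+1$ cross or coincide, then every other gap is separated from the gap $i$ by at least one of them. Hence $D=D_S$ satisfies
\begin{equation}\label{eq:min}
D(i,b)=\min\{D(i-1,b),D(i+1,b)\}+1\qquad\forall b\ne i.
\end{equation}
If they are distinct and do not cross, then no gap is separated from the gap $i$ by both, and
\begin{equation}\label{eq:max}
D(i,b)=\max\{D(i-1,b),D(i+1,b)\}-1\qquad\forall b.
\end{equation}

We argue by induction on $n$, and for fixed $n$ on $\crs(M)$. The case $n=1$ is clear. For $n\ge2$, let $i+1$ be the first point which is the larger end of its chord in $M$. The chords of $M$ through $i$ and $i+1$ cross or coincide, so $D_M$ satisfies \eqref{eq:min}. By the triangle inequality, we have for $D=D_S$ and for $D=D_\eta$:
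\begin{equation}\label{eq:away}
D\le D_M\quad\Longleftrightarrow\quad D(a,b)\le D_M(a,b)\ \text{ for all }a,b\ne i.
\end{equation}

\smallskip\noindent\underline{Case 1}: The points $i$ and $i+1$ have different levels. Then $\eta_i$ is the average of $\eta_{i-1}$ and $\eta_{i+1}$, so $D_\eta$ satisfies \eqref{eq:max}. So does $D_S$ for every $S\in\cA(\eta)$. Let $D$ be any of these pseudometrics, and note that $D(i-1,i+1)=2$. If $\{i,i+1\}\in M$, then $D_M(i-1,i+1)=0$ and both sides of the identity vanish. Otherwise $D_{M^i}$ satisfies \eqref{eq:max}, and therefore the inequality $D\le D_{M^i}$ needs to be checked only for $a,b\neq i$. By \eqref{eq:away}, it is equivalent to $D\le D_M$. We may thus replace $M$ by $M^i$, which has fewer crossings.

\smallskip\noindent\underline{Case 2}: The points $i$ and $i+1$ have the same level, that is, $\eta_{i-1}=\eta_{i+1}$. The involution $S\mapsto S^i$ preserves $\cA(\eta)$, and by \eqref{eq:away} it preserves the condition $D_S\le D_M$. Hence only the matchings that contain the chord $\{i,i+1\}$ survive in the sum. Delete these two points and the gap $i$, and identify the gaps $i-1$ and $i+1$. The walk $\eta$ becomes a shorter walk $\eta^*$, and the adapted matchings $S$ containing $\{i,i+1\}$ correspond bijectively to the matchings $S^*\in\cA(\eta^*)$, with $\crs(S^*)=\crs(S)$. On the new set of gaps define
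\[
D^*(a,b)=\min\big\{D_M(a,b),\ D_M(a,i-1)+D_M(i+1,b),\ D_M(a,i+1)+D_M(i-1,b)\big\}.
\]
Both $D_S$ and $D_\eta$ vanish at $(i-1,i+1)$. By the triangle inequality and \eqref{eq:away}, the conditions $D_S\le D_M$ and $D_\eta\le D_M$ are equivalent to $D_{S^*}\le D^*$ and $D_{\eta^*}\le D^*$, respectively. In order to apply the induction hypothesis, it remains to find a matching $M^*$ with $D^*=D_{M^*}$.

Draw $M$ by straight chords in general position. Then $D_M(a,b)$ is the least number of crossings made by a path in the disk from the gap $a$ to the gap $b$. Join the points $i$ and $i+1$ by a short arc outside the disk, and enlarge the disk so as to contain it. In the new picture the least number of crossings is $D^*(a,b)$. Renumber the remaining points and gaps. We have $D^*(a,b)\equiv b-a\pmod 2$ and $D^*(j-1,j)=1$. For points $j<l$ put
\[
m(j,l)=\tfrac12\big(D^*(j-1,l-1)+D^*(j,l)-D^*(j,l-1)-D^*(j-1,l)\big)\in\ZZ.
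\]
A path from the gap $j-1$ to the gap $l-1$ meets any path from the gap $j$ to the gap $l$. Exchanging their tails shows that $m(j,l)\ge0$. By telescoping, for $a<b$ the sum of $m(j,l)$ over the pairs with exactly one element in $(a,b]$ equals $D^*(a,b)$. The case $b=a+1$ shows that $m$ is the indicator of a matching $M^*$, and the general case says that $D^*=D_{M^*}$.
\end{proof}

We turn to geometry, working over $\CC$. Let $V=\CC^n$ and $E=V\otimes\CC^2$. Denote by $\Fl$ the variety of complete flags $F_1\subset\dots\subset F_{2n}=E$, and by $p_i$ the $\mathbb{P}^1$-bundle map that forgets $F_i$. For $z\in\CC$ consider the operator
\[
A_z=\mathrm{Id}_V\otimes\begin{pmatrix}0&1\\0&z\end{pmatrix}
\]
and its centralizer $H_z\subset\GL(E)$, which contains $\GL(V)$. The group $H_z$ has finitely many orbits in $\Fl$. Indeed, for $z\ne0$ it is the symmetric subgroup $\GL_n\times\GL_n$. The group $H_0$ is generated by the unipotent radical of the stabilizer of $\ker A_0$ and the diagonal of its Levi factor, so the claim follows from the Bruhat decomposition.

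We shall use three known facts. The first is Melnikov's description \cite{Me06,Me13} of the conjugacy classes of upper triangular matrices of square zero, restated in terms of flags.

\begin{fact}\label{fact:mel}
The $H_0$-orbits of flags preserved by $A_0$ are indexed by matchings. The orbit of $S$ consists of the flags $F_i=\operatorname{span}(v_1,\dots,v_i)$, where $v_1,\dots,v_{2n}$ is a basis with $A_0v_j=v_i$ for every chord $\{i<j\}$ of $S$. Its closure $Y_S$ has dimension $n(n-1)-\crs(S)$, and $Y_M\subseteq Y_S$ if and only if $D_S\le D_M$.
\end{fact}

\noindent For a flag in the orbit of $S$, the rank of $A_0$ on $F_b/F_a$ is the number of chords inside $(a,b]$, which is $(b-a-D_S(a,b))/2$.

\begin{fact}[Brion {\cite[Theorem 1]{Br03}}]\label{fact:brion}
Let $Y\subseteq\Fl$ be an irreducible subvariety whose cycle class is a sum of distinct Schubert classes. Then $Y$ is normal, and it has a flat degeneration in $\Fl$ to the reduced union of the corresponding Schubert varieties.
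\end{fact}

The third fact collects what we need about Du Bois singularities. This is a local property of reduced schemes, which is preserved by taking products with smooth varieties.

\begin{fact}\label{fact:DB}
\begin{enumerate}[label=(\alph*)]
\item Rational singularities are Du Bois \cite{Kov}. Reduced unions of Schubert varieties are Du Bois, since they are Frobenius split in all positive characteristics \cite{BK,Sch}.
\item In a flat projective family over a smooth curve, the fibers near a Du Bois fiber are Du Bois \cite{KS}.
\item If $Y_1,\dots,Y_q$ are closed Du Bois subschemes of a smooth projective variety and $\sum_j m_j\one_{Y_j}=0$ with $m_j\in\ZZ$, then $\sum_j m_j[\cO_{Y_j}]=0$ in $K$-theory. This is the additivity of the degree zero part of the Du Bois complex \cite{DB,BSY}.
\end{enumerate}
\end{fact}

The next two lemmas follow the methods of Brion \cite{Br01,Br03}. For non-crossing matchings, the rationality of the singularities in Lemma \ref{lem:rational} is due to Perrin and Smirnov \cite{PS}.

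\begin{lem}\label{lem:orbit}
Let $Y\subseteq\Fl$ be the closure of an $H_z$-orbit.
\begin{enumerate}[label=(\roman*)]
\item If $\dim p_i(Y)=\dim Y$, then $Y\to p_i(Y)$ is birational.
\item $Y$ is normal, and every flat limit of $\GL(E)$-translates of $Y$ is reduced and Du Bois.
\end{enumerate}
\end{lem}

\begin{proof}
The stabilizer in $H_z$ of a partial flag is the group of units of an algebra, hence it is connected. In the situation of (i), the stabilizer of a flag $F$ in the dense orbit has finite index in the stabilizer of $p_i(F)$. The two are therefore equal, which proves (i).

The variety $p_i^{-1}(p_i(Y))$ is irreducible and $H_z$-stable, so it is again an orbit closure. By (i), the operator $p_i^*p_{i*}$ sends the class of an orbit closure to zero or to the class of an orbit closure. Given a Schubert class that occurs in $[Y]$ with coefficient $c$, a suitable composition of these operators sends $[Y]$ to $c\,[\Fl]$. Thus $c\le1$, and Fact \ref{fact:brion} applies. It shows that $Y$ is normal and has the same Hilbert polynomial as the reduced union $U$ of the Schubert varieties occurring in $[Y]$.

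Let $Y'$ be a flat limit of translates of $Y$. By Borel's fixed point theorem in the Hilbert scheme, translates of $Y'$ degenerate along a smooth curve to a Borel-stable subscheme $U'$. It has the cycle class of $Y$, so it contains $U$. It also has the Hilbert polynomial of $U$, so $U'=U$. Fact \ref{fact:DB}(a),(b) now shows that $Y'$ is reduced and Du Bois.
\end{proof}

\begin{lem}\label{lem:rational}
Each $Y_S$ has rational singularities. If $\{i,i+1\}\notin S$, then $Y_S$ and $Y_{S^i}$ have the same image $X$ under $p_i$, and $Rp_{i*}\cO_{Y_S}=\cO_X=Rp_{i*}\cO_{Y_{S^i}}$.
\end{lem}

\begin{proof}
For the second assertion we may assume that $\crs(S^i)=\crs(S)+1$. Interchanging $v_i$ and $v_{i+1}$ in Fact \ref{fact:mel} shows that the images coincide. Since $\dim Y_S=\dim Y_{S^i}+1$, we must have $\dim X=\dim Y_{S^i}$ and $Y_S=p_i^{-1}(X)$. Hence $Rp_{i*}\cO_{Y_S}=\cO_X$, and $X$ is normal because $Y_S$ is. The map $Y_{S^i}\to X$ is birational by Lemma \ref{lem:orbit}, so $p_{i*}\cO_{Y_{S^i}}=\cO_X$. The fibers of $p_i$ are curves, so $R^1p_{i*}\cO_{Y_{S^i}}$ is a quotient of $R^1p_{i*}\cO_{\Fl}=0$. This proves the second assertion.

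It also follows that if $Y_{S^i}$ has rational singularities, then so do $X$ and $Y_S$. The only matching in which no such move increases the number of crossings is the one with chords $\{i,n+i\}$. Its orbit is closed and isomorphic to the flag variety of $V$. The first assertion follows by downward induction on $\crs(S)$.
\end{proof}

Given a walk $\eta$, put $\omega_i=1$ if $\eta_i>\eta_{i-1}$, and $\omega_i=0$ otherwise. For $z\ne0$, let $Y_\eta(z)\subset\Fl$ consist of the flags preserved by $A_z$ such that $A_z$ acts on $F_i/F_{i-1}$ by the scalar $z\omega_i$. Such a flag is obtained by shuffling complete flags of the two eigenspaces of $A_z$, in the order prescribed by $\eta$. Each eigenspace is a copy of $V$. Thus $Y_\eta(z)$ is a closed $H_z$-orbit, which is $\GL(V)$-equivariantly isomorphic to the product of two copies of the flag variety of $V$. Let $Y_\eta(0)$ be the flat limit of $Y_\eta(z)$ as $z\to0$.

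\begin{prop}\label{prop:core}
The scheme $Y_\eta(0)$ is reduced and Du Bois, and
\[
\one_{Y_\eta(0)}=\sum_{S\in\cA(\eta)}(-1)^{\crs(S)}\,\one_{Y_S}.
\]
\end{prop}

\begin{proof}
The varieties $Y_\eta(z)$ with $z\neq0$ are translates of one another, so the first assertion follows from Lemma \ref{lem:orbit}. By Fact \ref{fact:mel} and Lemma \ref{lem:euler}, the alternating sum is the indicator of the union $\Sigma$ of the orbits of all matchings $M$ with $D_\eta\le D_M$. We have to show that $Y_\eta(0)=\Sigma$ as sets.

For $F\in Y_\eta(z)$, the ranks of $A_z$ and $A_z-z$ on $F_b/F_a$ are the numbers of upward and downward steps of $\eta$ between $a$ and $b$. The smaller of them is $(b-a-D_\eta(a,b))/2$. A limit flag is preserved by $A_0$, so it lies in the orbit of some matching $M$. Since rank cannot increase in the limit, $D_\eta\le D_M$. Thus $Y_\eta(0)\subseteq\Sigma$.

For the converse, it suffices to show that $Y_S\subseteq Y_\eta(0)$ for every $S\in\cA(\eta)$. If two chords of $S$ cross, replace them by two non-crossing chords with the same four ends. This decreases $D_S$, strictly for some pair of gaps, and so it enlarges $Y_S$. The new matching is still adapted, since a chord of another level does not separate the four points. We may therefore assume that $S$ is non-crossing.

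Let $\{i<j\}$ be a chord of $S$. Each level occurs an even number of times strictly between $i$ and $j$. Hence $\eta_i=\eta_{j-1}$, and consequently $\omega_i\ne\omega_j$. Choose a basis of $V$ indexed by the chords, and if $u$ is the vector of the chord $\{i<j\}$, set
\[
v_i=u\otimes(1,z\omega_i),\qquad v_j=u\otimes(0,1).
\]
Then $A_zv_i=z\omega_iv_i$ and $A_zv_j=z\omega_jv_j+v_i$. The flag of this basis lies in $Y_\eta(z)$ for $z\neq0$, and in the orbit of $S$ for $z=0$. So $Y_\eta(0)$ meets this orbit. Finally, every element of $H_0$ has the form $g_0+g_1A_0$ with $g_0\in\GL(V)$ and $g_1\in\operatorname{End}(V)$. It is the limit of the elements $g_0+g_1A_z\in H_z$. Thus $Y_\eta(0)$ is $H_0$-stable, and it contains $Y_S$.
\end{proof}

Let $\Gr$ be a Grassmannian. We need Brion's positivity theorem \cite{Br02} in the following form, and we recall his argument.

\begin{lem}\label{lem:positive}
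Let $Z$ be a smooth irreducible projective variety, and let $\varphi:Z\to\Gr$ be a morphism with $\dim\varphi(Z)=\dim Z=\dim\Gr-c$. Then
\[
\varphi_*[\cO_Z]=\sum_\nu(-1)^{|\nu|-c}\,a^\nu\,[\cO_{X_\nu}]\qquad\text{with integers }a^\nu\ge0.
\]
\end{lem}

\begin{proof}
The basis dual to $([\cO_{X_\nu}])$ under the Euler characteristic pairing consists of the classes $\psi_*[\cO_{B}(-\Delta)]$. Here $\psi:B\to\Gr$ is a Bott-Samelson resolution of the opposite Schubert variety of dimension $|\nu|$, and the reduced normal crossing divisor $\Delta$ is the complement of the open cell. Translate $\psi$ by a general linear transformation. By Kleiman's theorem, $W=Z\times_{\Gr}B$ is empty or smooth of dimension $|\nu|-c$, the preimage $\Delta_W$ of $\Delta$ is a reduced normal crossing divisor, and $W\to\Gr$ is generically finite on every component. The coefficient of $[\cO_{X_\nu}]$ equals $\chi(W,\cO_W(-\Delta_W))$.

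The complement of the open cell in a Schubert variety of $\Gr$ is the support of a hyperplane section. Hence $\Delta_W$ is the round-up of a nef and big $\mathbb{Q}$-divisor with the same support. By the Kawamata-Viehweg theorem, $\cO_W(-\Delta_W)$ has no cohomology below degree $|\nu|-c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
There are finitely many pairs $(\lambda,\mu)$ with $d(\lambda)+d(\mu)=s$, and we may assume that there is at least one. Choose $n\ge1$ so that $\nu$ and all of these partitions have at most $n$ rows.

\smallskip\noindent\textbf{Step 1: From partitions to walks.} Put $P(\lambda)=\{\lambda_r+n-r\,;\,1\le r\le n\}$. For $j\ge-n$,
\begin{equation}\label{eq:count}
\#\{a\in P(\lambda)\,;\,a\ge j+n\}=d_j(\lambda)+\max\{-j,0\}.
\end{equation}
List the elements of $P(\lambda)$ and $P(\mu)$ together, with repetitions, as $\alpha_1\le\dots\le\alpha_{2n}$. By \eqref{eq:count} this sequence depends only on $s$. Note that $\sum_i\alpha_i=|\lambda|+|\mu|+n(n-1)$. Call a gap $1\le i<2n$ a \emph{tie} if $\alpha_i=\alpha_{i+1}$. No two ties are consecutive.

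Let $\eta$ be the walk whose $i$-th step goes up if $\alpha_i$ comes from $\mu$, and down if it comes from $\lambda$; at a tie we go first up and then down. By \eqref{eq:count}, for every gap $0\le i<2n$ which is not a tie,
\begin{equation}\label{eq:height}
\eta_i=d_j(\lambda)-d_j(\mu),\qquad\text{where } j=\alpha_{i+1}-n.
\end{equation}

\smallskip\noindent\textbf{Step 2: An expansion of the product.} Let $m=\alpha_{2n}+n+\nu_1$, and let $\Gr$ be the Grassmannian of $n$-dimensional quotients of $\CC^{2m}$. Its tautological bundle $\cQ$ is generated by sections $q_1,\dots,q_m,q_1',\dots,q_m'$. For a vector bundle $\cN$ write $e(\cN)=\sum_p(-1)^p[\Lambda^p\cN^*]$. This class is multiplicative in exact sequences, and it is the class of the zero scheme of any regular section. All direct images of $K$-theory classes are derived.

Let $\rho$ be the projection to $\Gr$ from the bundle of complete flags $U_1\subset\dots\subset U_n=\cQ$, and write $P(\lambda)=\{a_1<\dots<a_n\}$. The locus where $q_1,\dots,q_{a_r}\in U_{r-1}$ for all $r$ is the Kempf-Laksov resolution \cite{KeL} of $X_\lambda$. As $X_\lambda$ has rational singularities,
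\begin{equation}\label{eq:KL}
[\cO_{X_\lambda}]=\rho_*\prod_{r=1}^n e(U_r/U_{r-1})^{a_r}.
\end{equation}

Now let $\pi:\Fl(\cE)\to\Gr$ be the bundle of complete flags in $\cE=\cQ\otimes\CC^2$. Put $i(l)=\#\{i\,;\,\alpha_i<l\}$ and
\[
\cN=\bigoplus_{l=1}^m\cE/F_{i(l)},\qquad\text{so that}\qquad e(\cN)=\prod_{i=1}^{2n}e(F_i/F_{i-1})^{\alpha_i}.
\]
A $\GL(V)$-stable closed subscheme $Y\subseteq\Fl$ determines a subscheme $\cY\subseteq\Fl(\cE)$, which is a locally trivial bundle over $\Gr$ with fiber $Y$. Define
\[
\Phi(Y)=\pi_*\big(e(\cN)\cdot[\cO_{\cY}]\big).
\]
For $Y=Y_\eta(1)$, the variety $\cY$ is the fiber product of two copies of the flag bundle of $\cQ$. On it, $e(\cN)$ is the product of the classes that appear in \eqref{eq:KL} for $\lambda$ and for $\mu$. Hence $\Phi(Y_\eta(1))=[\cO_{X_\lambda}]\cdot[\cO_{X_\mu}]$. By flatness, $\Phi(Y_\eta(1))=\Phi(Y_\eta(0))$. By Proposition \ref{prop:core}, Lemma \ref{lem:rational} and Fact \ref{fact:DB}, applied in $\Fl(\cE)$, we get
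\begin{equation}\label{eq:expansion}
[\cO_{X_\lambda}]\cdot[\cO_{X_\mu}]=\sum_{S\in\cA(\eta)}(-1)^{\crs(S)}\,\Phi(Y_S).
\end{equation}
(This use of inclusion-exclusion is in the spirit of Knutson \cite{Kn}.)

Call a matching \emph{admissible} if it contains the chord $\{i,i+1\}$ for every tie $i$. We claim that the other matchings cancel in \eqref{eq:expansion}. Given such an $S\in\cA(\eta)$, let $i$ be the first tie with $\{i,i+1\}\notin S$. The points $i$ and $i+1$ have the same level, so $S\mapsto S^i$ is a sign-reversing involution on the non-admissible members of $\cA(\eta)$. None of the indices $i(l)$ is a tie, so $\cN$ is pulled back from the bundle of flags with $F_i$ omitted. By Lemma \ref{lem:rational} and the projection formula, $\Phi(Y_S)=\Phi(Y_{S^i})$. The claim follows.

\smallskip\noindent\textbf{Step 3: Positivity.} Let $S$ be admissible, and let $\widetilde Y\to Y_S$ be a projective $\GL(V)$-equivariant resolution. In the associated bundle over $\Gr$ with fiber $\widetilde Y$, let $Z$ be the zero scheme of the section of $\cN$ whose components are $\sigma_l=(q_l,q_l')$. The Grassmannian is the quotient by $\GL(V)$ of the set of surjections $\CC^{2m}\to V$, which is open in $E^m$. Accordingly, $Z$ is the quotient, by a free action of $\GL(V)$, of an open subset of the vector bundle
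\begin{equation}\label{eq:bundle}
\big\{(y,\sigma_1,\dots,\sigma_m)\in\widetilde Y\times E^m\ ;\ \sigma_l\in F_{i(l)}(y)\ \text{ for all }l\big\}.
\end{equation}
This open subset is non-empty, since the last $n$ vectors $\sigma_l$ are unconstrained. So $Z$ is smooth and irreducible, of the expected dimension
\[
\dim\Gr+\dim Y_S-\sum_i\alpha_i=\dim\Gr-\big(|\lambda|+|\mu|+\crs(S)\big).
\]
Since $Y_S$ has rational singularities, $\Phi(Y_S)=\varphi_*[\cO_Z]$, where $\varphi:Z\to\Gr$ is the projection.

We show that $\varphi$ is injective on a dense open set. It suffices to recover the flag $F$ from $\sigma_1,\dots,\sigma_m$ at a general point of \eqref{eq:bundle}. Let $1\le i\le 2n$ be an index which is not a tie, and put $l=\alpha_i+1$. Then $i(l)=i$, so $\sigma_l$ is a general vector of $F_i$ and
\[
F_i=F_{i-1}+\CC\sigma_l.
\]
If $i-1$ is a tie, then $\{i-1,i\}\in S$, so $A_0$ is non-zero on $F_i/F_{i-2}$. In this case we also have
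\[
F_{i-1}=F_{i-2}+\CC A_0\sigma_l.
\]
These formulas determine all the subspaces recursively. Lemma \ref{lem:positive} now gives
\[
\Phi(Y_S)=\sum_\kappa(-1)^{|\kappa|-|\lambda|-|\mu|-\crs(S)}\,a_S^\kappa\,[\cO_{X_\kappa}],
\]
with integers $a_S^\kappa\ge0$ that depend on $(\lambda,\mu)$ only through $s$. Substituting in \eqref{eq:expansion}, the signs $(-1)^{\crs(S)}$ cancel, and comparison with \eqref{eq:Buch} yields
\begin{equation}\label{eq:rule}
c_{\lambda\mu}^\nu=\sum_{S\text{ admissible}}a_S^\nu\cdot\one\{S\in\cA(\eta)\}.
\end{equation}

\smallskip\noindent\textbf{Step 4: The sets $R_p$.} Fix an admissible $S$. The condition $S\in\cA(\eta)$ says that certain pairs of points $i,i'$, determined by $S$, have the same level. Since $\eta_a\equiv a\pmod2$, such a requirement is equivalent to
\[
(\eta_{i-1},\eta_i)=(\eta_{i'-1},\eta_{i'})\ \text{ if $i-i'$ is even},\qquad(\eta_{i-1},\eta_i)=(\eta_{i'},\eta_{i'-1})\ \text{ if $i-i'$ is odd}.
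\]
The chords at the ties cross no other chord, and their ends always have the same level. They impose no condition, and the remaining points are not adjacent to any tie. By \eqref{eq:height}, there is therefore a finite set $R(S)\subset\ZZ\times\ZZ$, depending only on $S$ and $s$, such that $S\in\cA(\eta)$ if and only if $d_j(\lambda)-d_j(\mu)=d_{j'}(\lambda)-d_{j'}(\mu)$ for all $(j,j')\in R(S)$. Listing each $R(S)$ exactly $a_S^\nu$ times, we obtain the theorem from \eqref{eq:rule}.
\end{proof}

\begin{rem}
Crossings matter already for $n=2$ and $\alpha=(0,1,2,3)$. Modulo the $G_\nu$ with more than two rows, the matchings $\{12,34\}$, $\{14,23\}$ and $\{13,24\}$ contribute $G_{31}$, $G_{22}$ and $G_{32}$ to \eqref{eq:rule}. For $\lambda=(2)$, $\mu=(1,1)$ only the first one is adapted, while for their intersection and union all three are. Indeed, in two variables $G_2G_{11}=G_{31}$ and $G_1G_{21}=G_{31}+G_{22}+G_{32}$.
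\end{rem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We need a version of Theorem \ref{thm:HKS} in which the sum of the two arguments is fixed. The computation below is a weighted form of the one in \cite[Section 2]{HKS}.

\begin{lem}\label{lem:fiber}
Let $t$ and $f,g,h,k$ be as in Theorem \ref{thm:HKS}, and let $s\in\ZZ^N$. Let $w:\ZZ^N\to[0,\infty)$ be finitely supported, with
\begin{equation}\label{eq:weight}
w(s-x)=w(x)\quad\text{and}\quad w(x)w(y)\le w(T(x,y))\,w(T'(x,y))\qquad\forall x,y\in\ZZ^N.
\end{equation}
Then $\sum_xf(x)g(s-x)w(x)\le\sum_xh(x)k(s-x)w(x)$.
\end{lem}

\begin{proof}
Put $F(x)=f(x)g(s-x)w(x)$ and $H(x)=h(x)k(s-x)w(x)$. Given $x,y$, let $u=T(x,y)$ and $v=T'(x,y)$. Translating by $s-x-y$ and using (P1), we find $T(s-y,s-x)=s-v$ and $T'(s-y,s-x)=s-u$. Therefore
\begin{align*}
F(x)F(s-y)&=f(x)g(y)\cdot f(s-y)g(s-x)\cdot w(x)w(y)\\
&\le h(u)k(v)\cdot h(s-v)k(s-u)\cdot w(u)w(v)=H(u)H(s-v).
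\end{align*}
Theorem \ref{thm:HKS}, applied to $F$, $F(s-\cdot)$, $H$ and $H(s-\cdot)$, gives $(\sum F)^2\le(\sum H)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is enough to show that for every $\nu$ and every $s$,
\begin{equation}\label{eq:fiberwise}
\sum_{d(\lambda)+d(\mu)=s}f(\lambda)g(\mu)\,c_{\lambda\mu}^\nu\ \le\sum_{d(\lambda)+d(\mu)=s}h(\lambda)k(\mu)\,c_{\lambda\mu}^\nu .
\end{equation}
Let $R_1,\dots,R_q$ be given by Theorem \ref{thm:structure}. Choose a finite interval $J\subset\ZZ$ containing the support of $s$ and all indices that occur in these sets. We regard elements of $\ZZ^J$ as sequences vanishing outside $J$. View $f,g,h,k$ as functions on $\ZZ^J$ that vanish where \eqref{eq:diag} fails. They satisfy the assumption of Theorem \ref{thm:HKS}.

Let $\Omega_p$ be the set of $x\in\ZZ^J$ such that both $x$ and $s-x$ satisfy \eqref{eq:diag}, and $2x_j-s_j=2x_{j'}-s_{j'}$ for all $(j,j')\in R_p$. This is a finite set, invariant under $x\mapsto s-x$. It is defined by inequalities of the form $x_j-x_{j'}\le c$, so it is closed under $T$ and $T'$. Hence $w=\one_{\Omega_p}$ satisfies \eqref{eq:weight}. By Theorem \ref{thm:structure} we have $c_{\lambda\mu}^\nu=\sum_p\one_{\Omega_p}(d(\lambda))$. Applying Lemma \ref{lem:fiber} for each $p$ and summing, we obtain \eqref{eq:fiberwise}.
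\end{proof}

\section{Related inequalities}\label{sec:related}

\subsection{Okounkov's inequality in $K$-theory}

In this subsection, sums and roundings of partitions are taken row by row. The Schur positivity of the difference in \eqref{eq:Okounkov} below was proved in \cite{CCPS}. The passage from unions and intersections to midpoints follows the idea of \cite{LPP}.

\begin{thm}
For all $\lambda,\mu\in\YY$,
\begin{equation}\label{eq:Okounkov}
G_\lambda G_\mu\leG G_{\lfloor(\lambda+\mu)/2\rfloor}\,G_{\lceil(\lambda+\mu)/2\rceil}.
\end{equation}
More generally, if $\lambda^1+\dots+\lambda^q=\kappa$, then $\prod_{i=1}^qG_{\lambda^i}\leG\prod_{i=0}^{q-1}G_{\lfloor(\kappa+i)/q\rfloor}$.
\end{thm}

\begin{proof}
We may work in $n$ variables, with $n$ arbitrarily large. There the $G_\nu$ with at most $n$ rows are linearly independent and the others vanish. Let $\one=(1^n)$. A column of length $n$ has only one filling, so $G_{\nu+\one}=x_1\cdots x_nG_\nu$. Apply Corollary \ref{cor:TY} to $\lambda$ and $\mu+\one$, and divide by $x_1\cdots x_n$. This gives
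\[
G_\lambda G_\mu\leG G_{\lambda\wedge(\mu+\one)}\,G_{(\lambda-\one)\vee\mu}.
\]
In each row with $\lambda_r\ge\mu_r+2$, the unordered pair $\{\lambda_r,\mu_r\}$ has been replaced by $\{\lambda_r-1,\mu_r+1\}$. In the other rows it is unchanged. Repeat this step, interchanging the two partitions when necessary, until they differ by at most one in every row. One more application of Corollary \ref{cor:TY} proves \eqref{eq:Okounkov}.

By \eqref{eq:Buch}, the relation $\leG$ is preserved under multiplication by any $G_\nu$. For $i<j$ we may therefore replace $\lambda^i$ and $\lambda^j$ by the lower and upper roundings of their average. A replacement that changes anything either decreases the sum of the squares of all the parts, or preserves it and increases $\sum_ii|\lambda^i|$. The process thus stops. At that point $\lambda^1\le\dots\le\lambda^q\le\lambda^1+\one$, which forces $\lambda^{i}=\lfloor(\kappa+i-1)/q\rfloor$.
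\end{proof}

The numbers $c_{\lambda\mu}^\nu$ do not change when all three diagrams are transposed. Hence \eqref{eq:Okounkov} also gives the $K$-theoretic form of an inequality conjectured by Fomin, Fulton, Li and Poon \cite{FFLP} and proved for Schur functions in \cite{LPP}. Namely, if $\kappa_1\ge\kappa_2\ge\cdots$ lists the parts of $\lambda$ and $\mu$ together, then
\[
G_\lambda G_\mu\leG G_{(\kappa_1,\kappa_3,\dots)}\,G_{(\kappa_2,\kappa_4,\dots)}.
\]

\subsection{Inequalities for sets, and an FKG inequality}

For $A\subseteq\YY$ write $G(A)=\sum_{\lambda\in A}G_\lambda$. Theorem \ref{thm:main}, applied to indicators, says that for every mean and all $A,B\subseteq\YY$,
\[
G(A)\,G(B)\leG G(T(A,B))\,G(T'(A,B)).
\]
For $t(a,b)=\lfloor(a+b)/2\rfloor$ this has the form of the multiplicative Brunn-Minkowski inequality, with $G$ in place of volume.

Next, let $w:\YY\to[0,\infty)$ satisfy $w(\lambda)w(\mu)\le w(\lambda\wedge\mu)w(\lambda\vee\mu)$, and write $\langle u\rangle=\sum_\lambda u(\lambda)w(\lambda)G_\lambda$. If $u,v:\YY\to[0,\infty)$ are non-decreasing, then Theorem \ref{thm:main} with $t=\min$ and $(f,g,h,k)=(uw,vw,w,uvw)$ yields the correlation inequality
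\[
\langle u\rangle\langle v\rangle\leG\langle1\rangle\langle uv\rangle.
\]
We also note that summing \eqref{eq:fiberwise} over the sequences $s$ with $\sum_js_j=|\nu|$ gives Theorem \ref{thm:main} with Schur functions in place of Grothendieck polynomials. For $t=\min$ this recovers the Ahlswede-Daykin-Schur inequality of \cite{CCPS} for straight shapes.

\subsection{Means applied to rows}

One may also apply a mean to the rows of two partitions instead of their diagonals. The two procedures agree for $\min$ and $\max$, but not in general. Speyer \cite{Sp} showed that for partitions with at most $n$ rows, the Littlewood-Richardson coefficient $\lambda\mapsto c_{\lambda,s-\lambda}^\nu$ is a finite sum of $L$-log-concave functions, each invariant under $\lambda\mapsto s-\lambda$. Restricted to the set where $\lambda$ and $s-\lambda$ are both partitions, these functions satisfy \eqref{eq:weight} for every mean. Lemma \ref{lem:fiber} therefore gives the row-wise analogue of Theorem \ref{thm:main} for Schur functions. We do not know whether the row-wise analogue holds for Grothendieck polynomials and an arbitrary mean. Inequality \eqref{eq:Okounkov} is the case of the rounded average and of indicators of single partitions.

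\end{document}
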